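\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\swapnumbers \theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\numberwithin{equation}{section}

\title{Convergence of Riesz transforms with general measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for an $L^2$-bounded
antisymmetric singular integral in a metric space to have principal
values. For the $s$-dimensional Riesz transform in $\R^n$ we show that
the condition follows from the $L^2$-boundedness alone, for every
measure without atoms, if $s>1$ and $(s-1)(n-s-1)\leq 2n$. This
includes $s=2$ and $s=3$ in all codimensions, and all $s>1$ when
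$n\leq11$. In the same range we characterize geometrically the measures
with bounded Riesz transform. The main tool is an identity which writes
the square of the $L^2$-norm of the Riesz transform as a sum of squares
over all scales.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a separable metric space and $\mu$ a finite Borel
measure on $X$ for which Vitali's covering theorem holds with closed
balls. Let $K$ be a real Borel function, defined off the diagonal of
$X\times X$, with $K(x,y)=-K(y,x)$. Writing $B(x,r)$ for the open ball,
we set
$$
T_\epsilon f(x)=\int_{X\setminus B(x,\epsilon)}K(x,y)f(y)\,d\mu y,
\qquad T^*f(x)=\sup_{\epsilon>0}|T_\epsilon f(x)|.
$$
Sizes are measured by an increasing function
$h\colon(0,\infty)\to(0,\infty)$ with $h(2r)\leq C_1h(r)$. We assume
that
\begin{equation}\label{size}
\mu(B(x,r))\leq h(r),\qquad |K(x,y)|\leq\frac{C}{h(d(x,y))},
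\end{equation}
and that for $d(x,y)>2d(y,z)$,
\begin{equation}\label{smooth}
|K(x,y)-K(x,z)|\leq\frac{C\,d(y,z)}{d(x,y)h(d(x,y))}.
\end{equation}

Mattila and Verdera proved in \cite[Theorem 1.4]{MV} that if $T^*$ is
bounded in $L^2(\mu)$, then the operators $T_\epsilon$ converge weakly
to a bounded operator $T$ in $L^2(\mu)$. Pointwise convergence may
fail, as an example of David \cite{D2} shows. By
\cite[Theorem 1.6]{MV} it holds almost everywhere when $X=\R^n$ or
$\mu$ is doubling, and $\mu(B(x,r))/h(r)\to0$ as $r\to0$ for $\mu$
almost all $x$. For convolution kernels in $\R^n$, Jaye and Merch\'an
\cite{JM} replaced this zero density by asymptotic closeness of $\mu$
to a class of symmetric measures having small boundaries and enough
points of reflection symmetry. We first show that what is needed is
only the obvious necessary condition:

\begin{thm}\label{thm:crit}
Suppose that \eqref{size} and \eqref{smooth} hold and that $T^*$ is
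bounded in $L^2(\mu)$. Let $E$ be the set of those $x\in X$ for which
\begin{equation}\label{annuli}
\lim_{r\to0}\ \sup_{r<t<2r}
\left|\int_{B(x,t)\setminus B(x,r)}K(x,y)\,d\mu y\right|=0.
\end{equation}
Then for every $f\in L^2(\mu)$,
$$
\lim_{\epsilon\to0}T_\epsilon f(x)=Tf(x)
\quad\text{for $\mu$ almost all }x\in E,
$$
while $T_\epsilon1(x)$ has no finite limit for $x\notin E$. If $T^*$ is
also of weak type $(1,1)$, the limit exists $\mu$ almost everywhere in
$E$ for every $f\in L^1(\mu)$.
\end{thm}

Zero density implies \eqref{annuli} by \eqref{size}, so this contains
\cite[Theorem 1.6]{MV}.

Our main concern is the case in which one expects that no condition is
needed at all. For $0<s<n$ and a measure $\nu$ in $\R^n$ let
$$
R_\epsilon\nu(x)=\int_{\R^n\setminus B(x,\epsilon)}
\frac{x-y}{|x-y|^{s+1}}\,d\nu y.
$$
We say that the $s$-Riesz transform is bounded in $L^2(\mu)$ if the
operators $f\mapsto R_\epsilon(f\mu)$ are bounded in $L^2(\mu)$
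uniformly in $\epsilon$. It has long been conjectured that, for $\mu$
without atoms, this forces the principal values to exist; see the
introductions of \cite{MV} and \cite{JM}. The conjecture is known for
$s\leq1$, where the symmetrization of the kernel is non-negative, by
\cite{T1} and by \cite{MPV} combined with \cite{MV}. It is known for
$s\geq n-1$, where a maximum principle is available, by \cite{ENV},
\cite{NToV1}, \cite{NToV2} and \cite{MV}. For integers $1<s<n-1$, the
recent preprint \cite{O} solves the problem of David and Semmes, and so
gives the principal values, when $\mu$ is Ahlfors-David-regular. For
general measures the conjecture has been open, to our knowledge, for
every $s$ with $1<s<n-1$.

We shall prove it when
\begin{equation}\label{range}
1<s<n\quad\text{and}\quad(s-1)(n-s-1)\leq2n.
\end{equation}
The second inequality holds if $s\leq3$, if $s\geq n-3$, and for all
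$s$ if $n\leq11$.

\begin{thm}\label{thm:riesz}
Suppose \eqref{range}. Let $\mu$ be a Radon measure in $\R^n$ without
atoms such that the $s$-Riesz transform is bounded in $L^2(\mu)$. Then
for every $f\in L^1(\mu)$ the finite limit
$\lim_{\epsilon\to0}R_\epsilon(f\mu)(x)$ exists for $\mu$ almost all
$x\in\R^n$.
\end{thm}

No density, doubling or regularity hypothesis is made. With the known
case $s\leq1$, this settles the conjecture completely in $\R^n$ for
$n\leq11$. We do not settle it outside the range \eqref{range}.

The link between the two theorems is a square function estimate. Call
$\Psi$ \emph{admissible} if, for some $\varphi\in C^\infty([0,\infty))$
with compact support, either $\Psi(u)=\varphi(|u|)u$, or
$\Psi(u)=\varphi(|u|)$ and $\int_0^\infty\varphi(t)t^{s-1}\,dt=0$. Put
$$
G_\Psi(\nu)=\int\!\!\int_0^\infty\left|\frac1{r^s}
\int\Psi\Big(\frac{y-x}{r}\Big)\,d\nu y\right|^2\frac{dr}r\,d\nu x.
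$$

\begin{thm}\label{thm:square}
Suppose \eqref{range} and let $\Psi$ be admissible. If $\nu$ is a
compactly supported Radon measure with $\nu(B(x,r))\leq Mr^s$ for all
$x\in\R^n$ and $r>0$, then
$$
G_\Psi(\nu)\leq C\Big(\liminf_{\epsilon\to0}\int|R_\epsilon\nu|^2\,d\nu
+M^2\nu(\R^n)\Big),
$$
where $C$ depends only on $n$, $s$ and $\Psi$.
\end{thm}

The proof is a substitute for Melnikov's symmetrization, see
\cite{MMV}. Farag \cite{F} showed that the symmetrized Riesz kernel is
not pointwise non-negative in higher dimensions. We add to the product
of two Riesz kernels a term whose symmetrization vanishes, and we show
that the result is a \emph{positive definite} kernel in two of the
three points.

Theorems \ref{thm:riesz} and \ref{thm:square} have geometric
consequences. If $s$ is not an integer, let $\mathcal E_s$ be the Wolff
energy
$$
\mathcal E_s(\nu)=\int\!\!\int_0^\infty
\Big(\frac{\nu(B(x,r))}{r^s}\Big)^2\frac{dr}r\,d\nu x.
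$$
If $s$ is an integer, let it be the Jones energy
$$
\mathcal E_s(\nu)=\int\!\!\int_0^\infty\frac{\nu(B(x,r))}{r^s}
\left(\inf_L\int_{B(x,r)}\frac{\dist(y,L)^2}{r^{s+2}}\,d\nu y\right)
\frac{dr}r\,d\nu x,
$$
where $L$ runs over the affine $s$-planes.

\begin{thm}\label{thm:geom}
Suppose \eqref{range}.

\textup{(i)} Let $A\subset\R^n$ be a Borel set with
$0<\mathcal H^s(A)<\infty$. If the $s$-Riesz transform is bounded in
$L^2(\mathcal H^s|_A)$, then $s$ is an integer and $A$ is
$s$-rectifiable.

\textup{(ii)} Let $\mu$ be a Radon measure in $\R^n$ without atoms. The
$s$-Riesz transform is bounded in $L^2(\mu)$ if and only if there is a
constant $C$ such that $\mu(B(x,r))\leq Cr^s$ for all balls and
$\mathcal E_s(\mu|_Q)\leq C\mu(Q)$ for all cubes $Q$.
\end{thm}

For non-integer $s$, part (ii) is the conjecture of Mateu, Prat and
Verdera. It was known for $s<1$ by \cite{MPV} and for $s>n-1$ by
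\cite{JNRT}. For the Cauchy transform (ii) is in \cite{AT}, and for
$s=n-1$ in \cite{DT}.

Theorem~\ref{thm:crit} is proved in Section~2. Section~3, which is
independent of it, contains the sum of squares identity and the proof
of Theorem~\ref{thm:square}. The two are combined in Section~4 to give
Theorem~\ref{thm:riesz}. In Section~5 we deduce Theorem~\ref{thm:geom}
with the help of \cite{RT}, \cite{T2} and \cite{JNT}, and we explain
where the method stops.

\section{Proof of Theorem \ref{thm:crit}}

As in \cite{MV} and \cite{JM}, we compare $T_r1$ with averages of $T1$
at doubling scales. The passage to such scales goes back to \cite{DM}.

It is clear that $T_\epsilon1(x)$ can converge only if $x\in E$. For
$\rho>0$ let
$$
\Omega_\rho(x)=\sup\{|T_r1(x)-T_t1(x)|:0<r<t<2r,\ t<\rho\}.
$$
Since $T_t1(x)$ is left continuous in $t$, the supremum can be taken
over rationals, so $\Omega_\rho$ is a Borel function. By \eqref{size}
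it is bounded independently of $\rho$, and $E$ is the set where
$\Omega_\rho\to0$ as $\rho\to0$. Moreover,
\begin{equation}\label{chain}
|T_r1(x)-T_t1(x)|\leq(1+\log_2(t/r))\,\Omega_\rho(x)
\quad\text{for }0<r<t<\rho.
\end{equation}

We need two simple estimates. Splitting into dyadic annuli we get from
\eqref{size}
\begin{equation}\label{near}
\int_{B(x,r)\setminus\{x\}}d(x,y)|K(x,y)|\,d\mu y\leq Cr.
\end{equation}
Next, with $\eta(t)=\min\{1,(t-1)_+\}$, let
$$
S_r(x)=\frac1r\int_r^{2r}T_t1(x)\,dt
=\int\eta(d(x,y)/r)K(x,y)\,d\mu y.
$$
Then
\begin{equation}\label{far}
|S_r(x)-S_r(a)|\leq C\,d(x,a)/r\quad\text{for }d(x,a)<r/4.
\end{equation}
Indeed, the left hand side is at most
$$
\int_{X\setminus B(a,r)}|K(x,y)-K(a,y)|\,d\mu y+
\frac{d(x,a)}r\int_{B(x,3r)\setminus B(x,r/2)}|K(x,y)|\,d\mu y,
$$
and we apply \eqref{smooth} and antisymmetry on dyadic annuli to the
first term, and \eqref{size} to the second.

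By Egoroff's theorem, almost all of $E$ is covered by countably many
Borel sets $F$ on each of which $\Omega_\rho\to0$ uniformly. Fix such
an $F$, and a point $a\in F\cap\spt\mu$ which is a density point of $F$
and a Lebesgue point of $T1$. Almost all points of $F$ have these
properties. We shall show that $T_r1(a)$ converges.

Call $r$ doubling if $\mu(B(a,2r))\leq2C_1\mu(B(a,r))$. For such an $r$
let $\zeta(x)=1-\eta(d(x,a)/r)$ and write
$\langle g\rangle=\int g\zeta\,d\mu/\int\zeta\,d\mu$. Fix
$0<\delta<1/8$. For $0<\epsilon<\delta r$ we have by antisymmetry and
\eqref{near},
\begin{multline*}
\left|\int(T_\epsilon1-T_{\delta r}1)\zeta\,d\mu\right|
=\frac12\left|\iint_{\epsilon\leq d(x,y)<\delta r}
K(x,y)(\zeta(x)-\zeta(y))\,d\mu y\,d\mu x\right|\\
\leq\frac1r\int_{B(a,2r)}\int_{B(x,\delta r)\setminus\{x\}}
d(x,y)|K(x,y)|\,d\mu y\,d\mu x\leq C\delta\mu(B(a,2r)).
\end{multline*}
The weak convergence gives
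$|\langle T1\rangle-\langle T_{\delta r}1\rangle|\leq C\delta$. By
\eqref{far}, $|\langle S_{r/\delta}\rangle-S_{r/\delta}(a)|\leq
C\delta$. By \eqref{chain},
$$
|\langle T_{\delta r}1\rangle-\langle S_{r/\delta}\rangle|
+|S_{r/\delta}(a)-T_r1(a)|\leq
C_\delta\big(\langle\Omega_{2r/\delta}\rangle+\Omega_{2r/\delta}(a)\big).
$$
The right hand side is at most a multiple of
$$
\sup_F\Omega_{2r/\delta}+\frac{\mu(B(a,2r)\setminus F)}{\mu(B(a,2r))},
$$
which tends to $0$ with $r$. Also $\langle T1\rangle\to T1(a)$. As
$\delta$ is arbitrary,
\begin{equation}\label{doub}
T_r1(a)\to T1(a)\quad\text{as $r\to0$ through doubling radii.}
\end{equation}

Now let $r>0$ be arbitrary and put $r_j=2^{-j}r$. Let $k\geq1$ be the
first index for which $r_k$ is doubling, with $k=\infty$ if there is
none. For $0\leq j<k$,
$$
\mu(B(a,r_j))\leq(2C_1)^{-j}h(r)\leq2^{-j}h(r_j),
$$
and therefore
\begin{equation}\label{decay}
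\int_{B(a,r_j)\setminus B(a,r_{j+1})}|K(a,y)|\,d\mu y\leq C2^{-j}.
\end{equation}
If $k=\infty$ for some $r$, then $K(a,\cdot)$ is integrable and
$T_\epsilon1(a)$ converges. Otherwise, given a positive integer $N$, we
use \eqref{chain} for the first $N$ annuli and \eqref{decay} for the
others to obtain
$$
|T_r1(a)-T_{r_k}1(a)|\leq(N+1)\Omega_{2r}(a)+C2^{-N}.
$$
Letting $r\to0$ and then $N\to\infty$, we see from \eqref{doub} that
$T_r1(a)\to T1(a)$.

Thus $T_\epsilon1$ converges almost everywhere in $E$. If $f$ is
bounded and Lipschitz, so does
$$
T_\epsilon f(x)=f(x)T_\epsilon1(x)+
\int_{X\setminus B(x,\epsilon)}K(x,y)(f(y)-f(x))\,d\mu y,
$$
because of \eqref{near}. Such functions are dense in $L^2(\mu)$ and in
$L^1(\mu)$, so the maximal inequalities extend the convergence to these
spaces. For $f\in L^2(\mu)$ the convergence is dominated by $T^*f$, so
the pointwise limit agrees on $E$ with the weak limit $Tf$. The theorem
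follows.

\section{A sum of squares}

In this section $1<s<n$ and $\gamma=n-s$. The second inequality in
\eqref{range} will be used only to determine a sign.

Let $f\geq0$ be a bounded measurable function in $\R^n$ with compact
support, and put
$$
k(x)=\frac{|x|^{1-s}}{s-1},\qquad U=k*f,\qquad
Rf(x)=\int\frac{x-y}{|x-y|^{s+1}}f(y)\,dy.
$$
Then $U$ is a Lipschitz $C^1$ function and $\nabla U=-Rf$. Define
\begin{equation}\label{defW}
W(x)=\int\frac{U(y)-U(x)-(y-x)\cdot\nabla U(y)}{|y-x|^{s+1}}f(y)\,dy.
\end{equation}
We integrate this against $f(x)$. The term with $U(y)-U(x)$ is
absolutely integrable, as $s<n$, and antisymmetric in $x$ and $y$, so
it contributes nothing. In the other term we integrate first in $x$.
The result is
\begin{equation}\label{first}
\int W(x)f(x)\,dx=\int|Rf(y)|^2f(y)\,dy.
\end{equation}

For fixed $x$, $W(x)$ is a quadratic form in $f$, which we now
diagonalize. We have
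$$
W(x)=\iint q(u,v)f(x+u)f(x+v)\,du\,dv,
$$
where
$$
q(u,v)=\frac{k(u-v)-k(v)-u\cdot\nabla k(u-v)}{|u|^{s+1}}.
$$
Using Taylor's formula in the first case, we find
\begin{equation}\label{qbound}
|q(u,v)|\leq C\begin{cases}
|u|^{1-s}|v|^{-s-1}&\text{if }|u|\leq|v|/2,\\
|v|^{1-s}|u|^{-s-1}&\text{if }|v|\leq|u|/2,\\
|u|^{-s}|u-v|^{-s}&\text{otherwise.}
\end{cases}
\end{equation}
The kernel $q$ is rotation invariant and homogeneous of degree $-2s$.
So for $a,b\in\R$ and $\theta,\theta'\in S^{n-1}$ we can write
$$
q(e^a\theta,e^b\theta')=e^{-s(a+b)}Q(a-b,\theta\cdot\theta').
$$
By \eqref{qbound},
$\iint|Q(\tau,\theta\cdot\theta')|\,d\theta'\,d\tau<\infty$. Hence $Q$
is the kernel of a bounded operator $\mathcal Q$ in
$L^2(\R\times S^{n-1})$ which commutes with translations and rotations.
Moreover,
$$
W(x)=(\mathcal Qg,g),\qquad\text{where }
g(a,\theta)=e^{\gamma a}f(x+e^a\theta),
$$
and $g\in L^1\cap L^2$. If $Y$ is a spherical harmonic of degree $l$,
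then by the Funk-Hecke theorem $\mathcal Q$ multiplies
$e^{i\omega a}Y(\theta)$ by a number $\lambda_l(\omega)$, bounded in
$l$ and $\omega$. Extending $Y$ to be homogeneous of degree $0$, we
have
\begin{equation}\label{lambda}
\lambda_l(\omega)Y(u)=\int q(u,v)|v|^{s+i\omega-n}Y(v)\,dv
\quad\text{for }|u|=1.
\end{equation}

To compute this integral, recall from \cite[Chapter IV, Theorem 4.1]{SW}
that for $0<\Re t<n$ the Fourier transform of $|v|^{t-n}Y(v)$ is
$$
i^{-l}\pi^{n/2-t}\frac{\Gamma(\frac{l+t}2)}{\Gamma(\frac{l+n-t}2)}
|\xi|^{-t}Y(\xi).
$$
This gives, for $0<\Re t<s-1$, the classical formula
\begin{equation}\label{potential}
\int k(u-v)|v|^{t-n}Y(v)\,dv=c_0m_l(t)|u|^{t-s+1}Y(u),
\end{equation}
where
$$
m_l(t)=\frac{\Gamma(\frac{l+t}2)\,\Gamma(\frac{l+s-1-t}2)}
{\Gamma(\frac{l+n-t}2)\,\Gamma(\frac{l+\gamma+1+t}2)},\qquad
c_0=\frac{\pi^{n/2}\,\Gamma(\frac{\gamma+1}2)}{2\,\Gamma(\frac{s+1}2)}.
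$$
We apply $1-u\cdot\nabla_u$ to both sides of \eqref{potential}, which
is allowed since $\nabla k$ is locally integrable. For $|u|=1$ and
$0<\Re t<s-1$ we obtain
\begin{equation}\label{left}
\int(q(u,v)+k(v))|v|^{t-n}Y(v)\,dv=c_0(s-t)m_l(t)Y(u).
\end{equation}
Consider the function
\begin{multline*}
H(t)=\int_{|v|<1}(q(u,v)+k(v))|v|^{t-n}Y(v)\,dv\\
+\int_{|v|>1}q(u,v)|v|^{t-n}Y(v)\,dv
+\frac{\int_{S^{n-1}}Y}{(s-1)(s-1-t)}.
\end{multline*}
Both integrals in $v$ are holomorphic for $0<\Re t<s+1$. The last term
equals $\int_{|v|>1}k(v)|v|^{t-n}Y(v)\,dv$ if $\Re t<s-1$, and it
equals $-\int_{|v|<1}k(v)|v|^{t-n}Y(v)\,dv$ if $\Re t>s-1$. So $H(t)$
is the left hand side of \eqref{left} in the first case, and
$H(s+i\omega)$ is the right hand side of \eqref{lambda}. By analytic
continuation,
$$
\lambda_l(\omega)=-ic_0\,\omega\,m_l(s+i\omega),
$$
the singularity at $\omega=0$ for $l=1$ being removable.

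Let $Y$ run through a real orthonormal basis of spherical harmonics,
with $l$ denoting the degree of $Y$, and set
$$
F_Y(x,\omega)=\int|u|^{-s-i\omega}Y(u)f(x+u)\,du
=\iint g(a,\theta)e^{-i\omega a}Y(\theta)\,d\theta\,da.
$$
We apply Plancherel's theorem to $(\mathcal Qg,g)$, take real parts and
use \eqref{first}. This proves the basic identity
\begin{equation}\label{identity}
\int|Rf|^2f\,dx=\frac{c_0}{2\pi}\int\sum_Y\int_{\R}
w_l(\omega)|F_Y(x,\omega)|^2\,d\omega\,f(x)\,dx,
\end{equation}
where $w_l$ is the even continuous function
$$
w_l(\omega)=\omega\,\Im m_l(s+i\omega),\qquad
m_l(s+i\omega)=\frac{\Gamma(\frac{l+s+i\omega}2)\,
\Gamma(\frac{l-1-i\omega}2)}
{\Gamma(\frac{l+\gamma-i\omega}2)\,\Gamma(\frac{l+n+1+i\omega}2)}.
$$

From now on we assume \eqref{range}. We claim that
\begin{equation}\label{positive}
w_l(\omega)>0\quad\text{for all }l\geq0\text{ and }\omega\neq0.
\end{equation}
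Fix $\omega>0$ and let $\psi=\Gamma'/\Gamma$. For $\xi>0$ put
$\alpha(\xi)=\Im\log\Gamma(\frac{\xi+i\omega}2)$, with the branch of
$\log\Gamma$ which is real on the positive axis. Then
$$
\rho(\xi):=\alpha'(\xi)=\frac12\Im\psi\Big(\frac{\xi+i\omega}2\Big)
=\sum_{j=0}^\infty\frac{\omega}{(\xi+2j)^2+\omega^2}
$$
is positive and decreasing, and
$\alpha(\xi+2)-\alpha(\xi)=\arg(\xi+i\omega)$. Here and below the
arguments of points of the upper half plane are taken in $(0,\pi)$.
Since
$$
\Gamma\Big(\frac{l-1-i\omega}2\Big)=
\frac{4\,\Gamma(\frac{l+3-i\omega}2)}{(l-1-i\omega)(l+1-i\omega)},
$$
we have $m_l(s+i\omega)=|m_l(s+i\omega)|e^{i(A_l-D_l)}$ with
\begin{align*}
A_l&=\arg(l-1+i\omega)+\arg(l+1+i\omega),\\
D_l&=\alpha(l+3)+\alpha(l+n+1)-\alpha(l+s)-\alpha(l+\gamma).
\end{align*}
Note that $A_0=\pi$ and $A_l<\pi$ for $l\geq1$. Thus \eqref{positive}
will follow from
\begin{equation}\label{phase}
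0<D_l<A_l.
\end{equation}

For the upper bound, observe that $s>1$ and $\rho$ is decreasing, so
$$
\alpha(l+n+1)-\alpha(l+s)\leq\alpha(l+\gamma+2)-\alpha(l+1),
$$
both sides being integrals of $\rho$ over intervals of length
$\gamma+1$. Hence
$$
D_l\leq\arg(l+\gamma+i\omega)+\arg(l+1+i\omega)<A_l.
$$

For the lower bound let $s_1=\min\{s,\gamma\}$ and
$s_2=\max\{s,\gamma\}$, so that
\begin{equation}\label{Dl}
D_l=\int_{l+s_2}^{l+n+1}\rho(\xi)\,d\xi-\int_{l+3}^{l+s_1}\rho(\xi)\,d\xi.
\end{equation}
This is obviously positive if $s_1\leq3$. For $s_1>3$ we use the fact
that $(\xi-1)\rho(\xi)$ is strictly increasing for $\xi>1$. To check
it, regard
$$
\partial_\omega\rho=\frac14\Re\psi'\Big(\frac{\xi+i\omega}2\Big)
$$
as a function of $(\xi,\omega)$. It is bounded and harmonic in the half
plane $\xi\geq1$. By the reflection formula
$\psi'(z)+\psi'(1-z)=\pi^2/\sin^2\pi z$, its boundary values are
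$\pi^2/(8\cosh^2(\pi\omega/2))$. Therefore Poisson's formula gives
\begin{equation}\label{poisson}
(\xi-1)\,\partial_\omega\rho=\frac\pi8\int_{\R}
\frac{(\xi-1)^2}{(\xi-1)^2+(\omega-v)^2}\,\frac{dv}{\cosh^2(\pi v/2)}.
\end{equation}
The right hand side is strictly increasing in $\xi$. As $\rho=0$ for
$\omega=0$, it remains to integrate in $\omega$.

Now put $\kappa=(l+s_1-1)\rho(l+s_1)$. Then
$\rho(\xi)>\kappa/(\xi-1)$ in the first integral of \eqref{Dl}, and
$\rho(\xi)<\kappa/(\xi-1)$ in the second. It follows that
$$
D_l>\kappa\log\frac{(l+n)(l+2)}{(l+s_1-1)(l+s_2-1)}\geq0,
$$
because the numerator minus the denominator is
$$
4l+2n-(s-1)(n-s-1)\geq0.
$$
This proves \eqref{phase} and \eqref{positive}.

For $l=0$ and $l=1$ we need more precise lower bounds. The expansion
$$
\frac{\Gamma(z+a)}{\Gamma(z+b)}=z^{a-b}
\Big(1+\frac{(a-b)(a+b-1)}{2z}+O(|z|^{-2})\Big),
$$
used with $z=\pm i\omega/2$, shows that as $\omega\to\infty$,
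$$
m_l(s+i\omega)=\Big(\frac\omega2\Big)^{-\gamma-1}
\Big(1+i\,\frac{(s+1)(\gamma+1)}{2\omega}+O(\omega^{-2})\Big).
$$
So $\omega^{\gamma+1}w_l(\omega)$ has a positive limit at infinity. At
the origin, $w_1(0)>0$ because $-i\omega\Gamma(-i\omega/2)\to2$.
Finally, $w_0(\omega)=\omega|m_0(s+i\omega)|\sin D_0$ with
$m_0(s)\neq0$. As $\omega\to0$, the quotient $D_0/\omega$ tends to the
expression \eqref{Dl} with $l=0$ and with $\rho$ replaced by
$\rho_0(\xi)=\frac14\psi'(\xi/2)$. This function is positive, and
$(\xi-1)\rho_0(\xi)$ is strictly increasing by \eqref{poisson} with
$\omega=0$. So the limit is positive by the argument just given.
Together with \eqref{positive} these facts yield, with $c>0$,
\begin{equation}\label{lower}
w_0(\omega)\geq\frac{c\,\omega^2}{(1+|\omega|)^{\gamma+3}},\qquad
w_1(\omega)\geq\frac{c}{(1+|\omega|)^{\gamma+1}}.
\end{equation}

We can now prove Theorem~\ref{thm:square}. Choose the basis so that its
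elements of degree one are multiples of the coordinates $\theta_i$.
Each component of an admissible $\Psi$ has the form $p(|u|)Y(u)$, where
either $l=0$ and $p$ is a multiple of $\varphi$, or $l=1$ and $p(t)$ is
a multiple of $t\varphi(t)$. The function $P(\tau)=e^{s\tau}p(e^\tau)$
belongs to the Schwartz class, and $\int P=0$ if $l=0$. By
\eqref{lower}, $|\widehat P(\omega)|^2\leq Cw_l(\omega)$. For $r=e^b$
we have
$$
\frac1{r^s}\int p(|u|/r)Y(u)f(x+u)\,du
=\iint P(a-b)g(a,\theta)Y(\theta)\,d\theta\,da.
$$
By Plancherel's theorem, the integral of the square of this quantity
with respect to $dr/r$ is at most
$C\int w_l(\omega)|F_Y(x,\omega)|^2\,d\omega$. All terms in
\eqref{identity} are non-negative, so
\begin{equation}\label{functions}
G_\Psi(f\,dx)\leq C\int|Rf|^2f\,dx.
\end{equation}

Let $\nu$ be as in the theorem. Take a smooth probability density
$\chi$ supported in $B(0,1)$, and put
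$\chi_\epsilon(x)=\epsilon^{-n}\chi(x/\epsilon)$ and
$f_\epsilon=\chi_\epsilon*\nu$. Then $Rf_\epsilon$ is the convolution
of $\nu$ with the mollified Riesz kernel. For $|x-y|<\epsilon$, the
value of this kernel at $y-z$ is $O(\epsilon^{-s})$ for all $z$, and it
differs from $(x-z)/|x-z|^{s+1}$ by $O(\epsilon|x-z|^{-s-1})$ if
$|x-z|\geq4\epsilon$. The growth condition gives
$|Rf_\epsilon(y)-R_\epsilon\nu(x)|\leq CM$, whence
\begin{align*}
\int|Rf_\epsilon|^2f_\epsilon\,dy
&=\iint|Rf_\epsilon(y)|^2\chi_\epsilon(y-x)\,dy\,d\nu x\\
&\leq2\int|R_\epsilon\nu|^2\,d\nu+CM^2\nu(\R^n).
\end{align*}
As $\epsilon\to0$, $f_\epsilon\,dx\to\nu$ weakly, and
$\int\Psi((y-x)/r)f_\epsilon(y)\,dy$ converges to
$\int\Psi((y-x)/r)\,d\nu y$ uniformly for $x\in\R^n$ and $r$ in compact
subsets of $(0,\infty)$. Hence
$G_\Psi(\nu)\leq\liminf_{\epsilon\to0}G_\Psi(f_\epsilon\,dx)$, and
Theorem~\ref{thm:square} follows from \eqref{functions}.

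The identity is particularly simple when $s=n-1$. Then
$c_0=\sigma/4$, where $\sigma$ is the area of $S^{n-1}$, and
$m_l(s+i\omega)=4/((l+n-1+i\omega)(l-1-i\omega))$. So
$\Re\lambda_l=(n/\sigma)|\lambda_l|^2$, and \eqref{identity} becomes
$$
\int|Rf|^2f\,dx=\frac n\sigma\iint
\frac{\big(U(y)-U(x)-(y-x)\cdot\nabla U(y)\big)^2}{|y-x|^{n+2}}
\,dy\,f(x)\,dx.
$$
The integrand is that of the monotonicity formula of Weiss \cite{W},
and \eqref{defW} may be seen as a non-local version of that formula.
Proving the positivity of a weighted quadratic form by means of
spherical harmonics and the Fourier transform in $\log|u|$ is a method
of Maz'ya; see \cite{MM} and, for the fractional Laplacian, \cite{E}.

\section{Proof of Theorem \ref{thm:riesz}}

The statement is local, so we may assume that $\mu$ has compact
support. Let $C_0$ be a bound for the norms of the truncated Riesz
transforms in $L^2(\mu)$.

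We first verify the growth condition, which is well known, see
\cite[p.~56]{D1}. For $B=B(a,r)$, antisymmetry and the Cauchy-Schwarz
inequality give
$$
\frac12\iint_{\substack{x,y\in B\\|x-y|\geq\epsilon}}
\frac{d\mu x\,d\mu y}{|x-y|^{s-1}}
=\int_B(x-a)\cdot R_\epsilon(\mu|_B)(x)\,d\mu x\leq C_0r\mu(B).
$$
Since $\mu$ has no atoms, letting $\epsilon\to0$ we obtain
$\frac12(2r)^{1-s}\mu(B)^2\leq C_0r\mu(B)$, that is,
\begin{equation}\label{growth}
\mu(B(a,r))\leq2^sC_0r^s.
\end{equation}
Thus \eqref{size} and \eqref{smooth} hold for each component of the
Riesz kernel, with $h(r)=2^sC_0r^s$. By \cite{NTV}, the growth
condition and the uniform $L^2$-boundedness of the truncations imply
that the maximal operators are bounded in $L^2(\mu)$ and of weak type
$(1,1)$. In view of Theorem~\ref{thm:crit}, we only have to prove
\eqref{annuli} for $\mu$ almost all $x$.

Choose a countable family $\mathcal F\subset C_c^\infty(0,\infty)$ such
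that every function in $C_c(0,\infty)$ is a uniform limit of members of
$\mathcal F$ supported in a common compact subset of $(0,\infty)$. Fix
$\varphi_0\in C_c^\infty(0,\infty)$ with
$\int\varphi_0(t)t^{s-1}\,dt=1$. For $\varphi\in\mathcal F$ the
functions
\begin{equation}\label{family}
\varphi(|u|)u\quad\text{and}\quad
\varphi(|u|)-\varphi_0(|u|)\int_0^\infty\varphi(t)t^{s-1}\,dt
\end{equation}
are admissible. Write $\mu_{x,r}(A)=r^{-s}\mu(x+rA)$. By
Theorem~\ref{thm:square}, for $\mu$ almost all $x$ we have
\begin{equation}\label{finite}
\int_0^\infty\left|\int\Psi\,d\mu_{x,r}\right|^2\frac{dr}r<\infty
\end{equation}
for all the functions $\Psi$ in \eqref{family}.

Fix such an $x$ and suppose that \eqref{annuli} fails there. Then there
are $\delta>0$, $r_j\to0$ and $t_j\in(1,2)$ such that
\begin{equation}\label{contra}
\left|\int_{1\leq|u|<t_j}\frac{u}{|u|^{s+1}}\,d\mu_{x,r_j}u\right|
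\geq\delta.
\end{equation}
By \eqref{growth} we may assume that $\mu_{x,r_j}$ converges weakly to
a Radon measure $\nu$, and that $t_j\to t_0$. The part of the integral
\eqref{finite} over $[r_j,2r_j]$ tends to $0$. By Fatou's lemma,
$\int\Psi(u/t)\,d\nu u=0$ for almost all $t\in[1,2]$, and by continuity
also for $t=1$. Consequently, with $c=\int\varphi_0(|u|)\,d\nu u$,
$$
\int\varphi(|u|)u\,d\nu u=0\quad\text{and}\quad
\int\varphi(|u|)\,d\nu u=c\int_0^\infty\varphi(t)t^{s-1}\,dt
$$
for all $\varphi\in\mathcal F$, and hence for all
$\varphi\in C_c(0,\infty)$. The second equation shows that $\nu$ gives
measure zero to the spheres centred at the origin. So the integrals in
\eqref{contra} converge to
$$
\int_{1\leq|u|<t_0}\frac{u}{|u|^{s+1}}\,d\nu u,
$$
which vanishes by the first equation. This contradiction proves
Theorem~\ref{thm:riesz}.

\section{Remarks on rectifiability}

Let us deduce Theorem~\ref{thm:geom}. Let $0<\mathcal H^s(A)<\infty$,
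and suppose that the principal values
$\lim_{\epsilon\to0}R_\epsilon(\mathcal H^s|_A)(x)$ exist for
$\mathcal H^s$ almost all $x\in A$. Ruiz de Villa and Tolsa \cite{RT}
proved that $s$ is then an integer, and Tolsa \cite{T2} proved that $A$
is then $s$-rectifiable. So (i) follows from Theorem~\ref{thm:riesz}.

The sufficiency of the conditions in (ii) is known for all $0<s<n$. It
is due to Mateu, Prat and Verdera \cite{MPV} for non-integer $s$ and to
Girela-Sarri\'on \cite{G} for integer $s$; both statements are recalled
in \cite[Sections 1.1 and 1.2]{JNT}. For the necessity we use the main
estimate of Jaye, Nazarov and Tolsa
\cite[Theorems 3.1 and 3.2, and Section 2.4]{JNT}. Let
$\Psi(u)=\varphi(|u|)u$, where $\varphi$ is smooth, non-increasing,
equal to $1$ on $[0,1]$ and supported in $[0,2)$. Their estimate says
that
$$
\mathcal E_s(\nu)\leq C\,G_\Psi(\nu)
$$
for every finite measure $\nu$ with $\sup_{x,r}r^{-s}\nu(B(x,r))<\infty$,
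with $C$ independent of $\nu$. If the $s$-Riesz transform is bounded in
$L^2(\mu)$, then $\mu$ satisfies \eqref{growth}, whose proof did not
use the compactness of the support. Theorem~\ref{thm:square} applied to
$\nu=\mu|_Q$ gives $G_\Psi(\mu|_Q)\leq CC_0^2\mu(Q)$, and (ii) follows.

One would like to have Theorems \ref{thm:riesz} and \ref{thm:geom} for
all $1<s<n$. We have not been able to prove or disprove this. The
identity \eqref{identity} holds in the whole range, and the second
inequality in \eqref{range} was used only to show that $D_l>0$. But
some restriction is needed for that, since
$$
\lim_{\omega\to0}\frac{2D_0}\omega=
\psi\Big(\frac32\Big)+\psi\Big(\frac{n+1}2\Big)
-\psi\Big(\frac s2\Big)-\psi\Big(\frac{n-s}2\Big).
$$
The first pair of integers not covered by \eqref{range} is $n=12$,
$s=6$. For it this limit is
$$
1+2\Big(\frac13+\frac15+\frac17+\frac19+\frac1{11}\Big)-4\log2
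=-0.016\ldots,
$$
so $w_0$ is negative near the origin. Thus the bound $n\leq11$ cannot
be improved with the quadratic form \eqref{defW}. On the other hand,
Sections 4 and 5 used \eqref{range} only through
Theorem~\ref{thm:square}. Any extension of that inequality would
therefore extend Theorems \ref{thm:riesz} and \ref{thm:geom} as well.

\end{document}
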